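\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\B}{\overline{\mathcal B}}
\newcommand{\En}{\mathcal E}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\git}{/\!\!/}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent\textsc{Proof:} }

\title{\textbf{K\"ahler--Einstein Metrics on the Moduli Spaces of
Binary Forms and Hypersurfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $\B_m$ be the moduli space of semistable complex binary forms of degree
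$m$. Avritzer and Lange \cite{AL} showed that the moduli space
$\overline{\mathcal H}_g$ of stable hyperelliptic curves has a birational
contraction
\[ f_g:\overline{\mathcal H}_g\longrightarrow \B_{2g+2}. \]
For $m\ge5$ the space $\B_m$ is a singular Fano variety of Picard number one.
One may therefore ask whether it has a K\"ahler--Einstein metric. For the
classical cases $\B_5=\mathbb P(1,2,3)$ and $\B_6=\mathbb P(1,2,3,5)$ it does
not. We prove that in large degree the answer is the opposite.

\begin{teo}\label{binary}
For all sufficiently large $m$ the Fano variety $\B_m$ is K-stable and carries
a unique K\"ahler--Einstein metric.
\end{teo}

This is a case of our main result, which concerns arbitrary irreducible
representations. We write $\mathbb P(V)$ for the space of lines in $V$.

\begin{teo}\label{main}
There is an absolute constant $C_0$ with the following property. Let
$G\subset SL(V)$ be a nontrivial connected semisimple group acting irreducibly
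on $V$, and suppose that
\[ \dim V\ \ge\ C_0\,(\dim G)^6 . \]
Then $\mathbb P(V)\git G$ is a K-stable Fano variety. In particular it carries
a unique K\"ahler--Einstein metric and its automorphism group is finite.
\end{teo}

So for a given semisimple group the conclusion holds for all but finitely many
irreducible representations. It holds for the GIT moduli space of hypersurfaces
of degree $d$ in $\mathbb P^n$ for all but finitely many pairs $(n,d)$ with
$d\ge13$. We do not compute $C_0$, and we do not determine the exceptions.

The space $\B_m$ is known in the theory of K-stability as a parameter space:
it is the moduli space of K\"ahler--Einstein intersections of two quadrics
\cite{SS}. Here we are concerned with the K-stability of the moduli space
itself. The corresponding question for moduli of vector bundles on a curve
appears in the list of problems \cite{XZ}, and the case of rank two is the
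subject of \cite{R2}. I know of no earlier result of this kind for binary forms
or hypersurfaces of large degree. The usual tools are hard to apply to them.
The rings of invariants are unknown, and there is no evident group of
symmetries. Tian's $\alpha$-invariant can be very small: for even $m$ the
quadratic invariant shows that $\alpha(\B_m)\le 2/(m+1)$.

Our proof uses the large dimension. By concentration of measure, the quotient
metric on $\mathbb P(V)\git G$ is close to being Einstein in an average sense.
By Schur's lemma, no first eigenfunction of the Laplacian of $\mathbb P(V)$ is
invariant, and this gives the quotient a spectral gap up to a small error. We
show that these two facts imply K-stability. The essential point is that the
admissible error depends neither on the dimension nor on the singularities.
Irreducibility plays a similar role in Kempf's semistability criterion
\cite{Ke}, and the principle that inequalities of Moser--Trudinger type improve
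in the absence of first eigenfunctions goes back to Moser and Aubin \cite{Au2}.

In Section 2 we bound the Monge--Amp\`ere energy of a small potential in terms
of the spectral gap. The auxiliary equation used there is the one by which
Berman approximates envelopes in \cite{Be2}. In Section 3 we deduce a criterion
for K-stability. We pass from a divisor to a ray of metrics as in \cite{RWN},
and use the convexity of the Ding functional as in \cite{Be1}. In Section 4 we
verify the criterion for $\mathbb P(V)\git G$. Section 5 contains the proofs of
the two theorems and the application to hyperelliptic curves.

\section{An estimate for the Monge--Amp\`ere energy}

A {\it Fano variety} is a normal complex projective variety $X$ with klt
singularities such that $-K_X$ is ample. Put $N=\dim X$ and
$dd^c=\frac{i}{2\pi}\partial\bar\partial$. In this section and the next we fix
a continuous metric on $-K_X$ with plurisubharmonic (psh) local weights $\phi$.
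We assume that its curvature $\omega=dd^c\phi$ is a smooth K\"ahler form on a
dense Zariski open subset $U$ of the smooth locus.

The metric defines two probability measures, both carried by $U$:
\[ \nu=\frac{\omega^N}{(-K_X)^N},\qquad
   \mu=\mathrm{const}\cdot e^{-\phi}\,|dz_1\wedge\dots\wedge dz_N|^2 . \]
The metric is K\"ahler--Einstein when $\mu=\nu$. For a real function $f$ on $U$
put $\Delta f=\phi^{i\bar j}f_{i\bar j}$ and
$|\partial f|^2=\phi^{i\bar j}f_if_{\bar j}$. We write $\Var(f)$ for the
variance of $f$ with respect to $\nu$. For $\lambda>1$ and $\eps>0$ consider
the following weak Poincar\'e inequality.

\begin{quote}
$(P_{\lambda,\eps})$ \ There is a compact set $\Omega\subset U$ such that every
bounded smooth function $f$ on $U$ satisfies
\[ \lambda\Var(f)\le\int_\Omega|\partial f|^2\,d\nu+\eps\sup|f|^2 . \]
\end{quote}

Pluripotential theory on $X$ is understood on a resolution $\widetilde X$ which
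is an isomorphism over $U$. The {\it energy} of a bounded $\omega$-psh function
$\varphi$ is
\[ \En(\varphi)=\frac1{(N+1)\int\omega^N}\sum_{j=0}^N
 \int\varphi\;\omega_\varphi^{\,j}\wedge\omega^{N-j},
 \qquad \omega_\varphi=\omega+dd^c\varphi . \]
It is monotone, continuous along bounded decreasing sequences, and concave
(see \cite{BB}). Concavity means that, with
$\nu_u=\omega_u^N/\int\omega^N$,
\begin{equation}\label{conc}
 \En(w)\le\En(u)+\int(w-u)\,d\nu_u .
\end{equation}
In particular $\En(w)\le\int w\,d\nu$.

\begin{prop}\label{energy}
For every $\lambda>1$ there are constants $\kappa>\frac12$ and $C$, depending
only on $\lambda$, with the following property. If $(P_{\lambda,\eps})$ holds
and $\varphi$ is $\omega$-psh with $|\varphi|\le a\le1$, then
\[ \En(\varphi)\le\int\varphi\,d\nu-\kappa\Var(\varphi)+C(a^3+\eps). \]
\end{prop}

\pf {\it I. The smooth case.} We first prove the statement for an arbitrary
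compact K\"ahler manifold $(X,\omega)$, with $\Omega=U=X$ and $\nu$ the
normalized volume form. Choose $\beta>0$ and $\kappa$ such that
\[ \kappa':=\frac{\beta\lambda}{2(\beta+\lambda)}>\kappa>\frac12 . \]
All implied constants below depend only on $\lambda$. Norms and scalar products
are those of $L^2(\nu)$, and $\tilde f=f-\int f\,d\nu$.

Let $g\ge\varphi$ be a smooth function with $|g|\le2a$. By the theorem of Aubin
and Yau \cite{Au1,Ya}, for each $s\in[0,1]$ there is a unique smooth K\"ahler
potential $u_s$ with
\[ \nu_{u_s}=e^{\rho_s}\nu,\qquad \rho_s=\beta(u_s-sg). \]
We have $u_0=0$, and the maximum principle gives $|u_s|\le2a$.

Fix $s$ and write $u=u_s$, $\rho=\rho_s$. Since $\rho=O(a)$ and
$\int e^\rho d\nu=1$, we have $\int\rho\,d\nu=O(a^2)$. Applying
$\log(1+t)\le t$ to the eigenvalues of $dd^cu$ with respect to $\omega$, we see
that
\[ h:=\Delta u-\rho\ \ge\ 0,\qquad \int h\,d\nu=-\int\rho\,d\nu=O(a^2). \]
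Hence $\int\tilde uh\,d\nu=O(a^3)$, with no dependence on $N$. It follows that
\[ \int|\partial u|^2d\nu=-\int\tilde u\,(\rho+h)\,d\nu
  =\beta s\langle\tilde u,\tilde g\rangle-\beta\|\tilde u\|^2+O(a^3). \]
Put $e=a^3+\eps$. The Poincar\'e inequality gives
$(\lambda+\beta)\|\tilde u\|^2\le\beta s\|\tilde u\|\,\|\tilde g\|+O(e)$, so
\[ \|\tilde u\|\le\frac{\beta s}{\lambda+\beta}\,\|\tilde g\|+O(\sqrt e). \]
Therefore
\begin{align}
 \int g\,d\nu_{u_s}-\int g\,d\nu
 &=\int\tilde g\,(e^\rho-1)\,d\nu
  =\beta\langle\tilde g,\tilde u-s\tilde g\rangle+O(a^3)\nonumber\\
 &\le-2\kappa's\,\|\tilde g\|^2+O\bigl(\sqrt e\,\|\tilde g\|+e\bigr).
 \label{slope}
\end{align}

Now let $w$ be bounded and $\omega$-psh with
$\int e^{\beta(w-s'g)}d\nu\le1$ for some $s'$. Jensen's inequality for the
measure $\nu_{u_s}$ gives $\int(\beta(w-s'g)-\rho_s)\,d\nu_{u_s}\le0$. Together
with (\ref{conc}) this yields
\begin{equation}\label{step}
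 \En(w)\le\En(u_s)+(s'-s)\int g\,d\nu_{u_s}.
\end{equation}
With $w=\varphi$ and $s=s'=1$ we get $\En(\varphi)\le\En(u_1)$. Next take
$w=u_{s'}$ in (\ref{step}), insert (\ref{slope}), and sum over a partition of
$[0,1]$ whose mesh tends to zero. We obtain
\[ \En(\varphi)\le\En(u_1)
 \le\int g\,d\nu-\kappa'\|\tilde g\|^2+O\bigl(\sqrt e\,\|\tilde g\|+e\bigr)
 \le\int g\,d\nu-\kappa\Var(g)+O(e). \]
As $\varphi$ is upper semicontinuous, we can let $g$ decrease to $\varphi$.
This proves the smooth case.

\medskip
{\it II. The general case.} Let $\alpha$ be a K\"ahler form on $\widetilde X$,
and let $U_\delta\supset\Omega$ be compact sets which exhaust $U$ as
$\delta\to0$. There are continuous functions $w_\delta$ on $\widetilde X$,
vanishing near $U_\delta$, such that $0\le w_\delta\le\delta$ and
\[ \omega_\delta=\omega+\delta\alpha+dd^cw_\delta \]
is a smooth K\"ahler form. Indeed, Richberg's theorem \cite[I.5.E]{De} gives
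for every $b>0$ a continuous $w'$ with $b\le w'\le2b$ such that
$\omega+\delta\alpha+dd^cw'$ is smooth and at least $\delta\alpha/2$. Take a
cutoff function $\vartheta$ supported in $U$ and equal to $1$ near $U_\delta$.
For small $b$, a regularized maximum of $0$ and $w'-3b\vartheta$ has the
required properties.

The normalized volume forms of the $\omega_\delta$ converge to $\nu$ pointwise
on $U$, hence in total variation. Moreover $\omega_\delta\to\omega$ uniformly
on $\Omega$. So for small $\delta$ the manifold $(\widetilde X,\omega_\delta)$
satisfies $(P_{(1+\lambda)/2,\,2\eps})$. Apply Part I to the
$\omega_\delta$-psh function $\varphi-w_\delta$. (Part I applies equally to
bounds $a\le2$.) Its energy is
$\En_{\omega+\delta\alpha}(\varphi)-\En_{\omega+\delta\alpha}(w_\delta)$, which
tends to $\En(\varphi)$. Letting $\delta\to0$ gives the assertion. \qed

\section{A criterion for K-stability}

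Let $F$ be a prime divisor on a smooth birational model of $X$. Let
$v=\operatorname{ord}_F$, and let $A(F)$ be the log discrepancy of $F$. Denote
by $Y\ge0$ a random variable with
\[ \Prob(Y\ge y)=\frac{\vol(-K_X-yF)}{\vol(-K_X)}\qquad(y\ge0). \]
Let $S(F)$ be its mean and $\sigma(F)$ its standard deviation. By the valuative
criterion \cite{Fu,Li,BX}, the variety $X$ is K-stable if and only if
$A(F)>S(F)$ for all $F$.

In the sequel $k$ runs through the positive multiples of the Cartier index of
$K_X$. If $(s_i)$ is a basis of $H^0(X,-kK_X)$ adapted to the filtration by
$v$, the distribution of the numbers $v(s_i)/k$ tends to that of $Y$. It is the
distribution of the first coordinate on the Okounkov body of a flag beginning
with $F$ (see \cite{LM}). So $Y$ is bounded, $\sigma(F)>0$, and by the
Brunn--Minkowski theorem $Y$ has a log-concave density. Put
$Z=(Y-S(F))/\sigma(F)$. There are absolute constants $c_1,C_1>0$ with
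\begin{equation}\label{tails}
 \Prob(|Z|\ge t)\le C_1e^{-c_1t},\qquad \Ex\,Z_+\ge c_1 .
\end{equation}
The first inequality is Borell's lemma \cite{Bo}. The second follows from it
and H\"older's inequality, since $\Ex Z=0$ and $\Ex Z^2=1$.

\begin{teo}\label{crit}
For every $\lambda>1$ there is an $\eps>0$, depending only on $\lambda$, with
the following property. Let $X$ be a Fano variety of any dimension, with a
metric as in Section 2. Suppose that $(P_{\lambda,\eps})$ holds and that
\begin{equation}\label{ricci}
 \Bigl\|\frac{d\mu}{d\nu}-1\Bigr\|_{L^2(\nu)}\le\eps .
\end{equation}
Then $A(F)-S(F)\ge\eps\,\sigma(F)$ for every prime divisor $F$ over $X$. In
particular $X$ is K-stable.
\end{teo}

We use two known results. For a continuous function $g$, let $Pg$ be the
largest $\omega$-psh function below $g$, and let $B_k(g)$ be the set of
$s\in H^0(X,-kK_X)$ with $|s|^2\le e^{kg}$ everywhere. Put
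$N_k=h^0(X,-kK_X)$.

\medskip\noindent
(BB) (Berman--Boucksom \cite[Theorem A]{BB}, applied on $\widetilde X$.) One has
\[ \lim_{k\to\infty}\frac1{kN_k}\log\frac{\vol B_k(g)}{\vol B_k(0)}=\En(Pg). \]

\noindent
(B) (Berndtsson \cite{Bn}; for singular $X$ see \cite[Appendix C]{BBEGZ}.) Let
$\varphi_t$, $t>0$, be functions on $X$ such that
$(x,z)\mapsto\varphi_{\operatorname{Re}z}(x)$ is locally bounded and
$\omega$-psh on $X\times\{\operatorname{Re}z>0\}$. Then
$t\mapsto-\log\int e^{-\varphi_t}d\mu$ is convex.

\medskip
Fix $F$ and write $A,S,\sigma$ for its invariants. Let $\mathcal S$ be the set
of all nonzero sections $s\in H^0(X,-kK_X)$, for all $k$, with $\sup|s|\le1$.
For $s\in\mathcal S$ put
\[ \ell_s=\tfrac1k\log|s|^2,\qquad y_s=v(s)/k . \]
The functions $\ell_s$ are $\omega$-psh and nonpositive.

\begin{lema}\label{lower}
Let $\chi:[0,\infty)\to\mathbb R$ be bounded and nondecreasing. If $\psi$ is
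bounded and $\omega$-psh, and $\psi\ge\ell_s+\chi(y_s)$ for all
$s\in\mathcal S$, then $\En(\psi)\ge\Ex\,\chi(Y)$.
\end{lema}

\pf Let $g\ge\psi$ be continuous. By John's theorem there is a Hermitian norm
on $H^0(X,-kK_X)$ whose unit ball $B$ satisfies
$B\subset B_k(0)\subset\sqrt{2N_k}\,B$. Choose an orthonormal basis $(s_i)$
adapted to $v$. Then $s_i\in\mathcal S$, so
$e^{k\chi(y_{s_i})/2}s_i\in B_k(g)$. As $B_k(g)$ is the unit ball of a norm, it
contains the image of $N_k^{-1/2}B$ under the diagonal map with entries
$e^{k\chi(y_{s_i})/2}$. Hence
\[ \frac1{kN_k}\log\frac{\vol B_k(g)}{\vol B_k(0)}
 \ge\frac1{N_k}\sum_i\chi(y_{s_i})-\frac{\log(2N_k^2)}k . \]
By (BB) we get $\En(Pg)\ge\Ex\,\chi(Y)$. When $g$ decreases to $\psi$, so does
$Pg$. \qed

\begin{lema}\label{ray}
Let $T>0$ and $t>0$. There is a bounded $\omega$-psh function
$\varphi_t\le tT$ such that\\
{\rm (a)} $\nu(\varphi_t\ge c)\ge\Prob\bigl(t\min(Z,T)\ge c\bigr)$ for all
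$c\in\mathbb R$;\\
{\rm (b)} $\En(\varphi_t)\ge t\,\Ex\min(Z,T)$;\\
{\rm (c)} $\int e^{-\varphi_t}d\mu\ge e^{-t(A-S)/\sigma}$.
\end{lema}

\pf Put $\chi(y)=\min((y-S)/\sigma,\,T)$, so that $\chi(Y)=\min(Z,T)$. Define
\[ \varphi_{\operatorname{Re}z}(x)=
 \Bigl(\sup_{s\in\mathcal S}\
 \bigl(\ell_s(x)+\chi(y_s)\operatorname{Re}z\bigr)\Bigr)^*, \]
where the star denotes upper semicontinuous regularization on
$X\times\{\operatorname{Re}z>0\}$. This function is $\omega$-psh, and
$\varphi_t\le tT$.

(a) For $y\ge0$ with $\Prob(Y\ge y)>0$ let
$\psi_y=(\sup\{\ell_s:y_s\ge y\})^*\le0$. For $b>0$ apply Lemma \ref{lower} to
$\max(\psi_y+b,0)$ and the step function $b\,1_{[y,\infty)}$. This gives
\[ \int\max(\psi_y+b,0)\,d\nu\ \ge\ \En\bigl(\max(\psi_y+b,0)\bigr)
 \ \ge\ b\,\Prob(Y\ge y). \]
Dividing by $b$ and letting $b\to0$, we find
$\nu(\psi_y=0)\ge\Prob(Y\ge y)$. Since $\varphi_t\ge\psi_y+t\chi(y)$, this
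implies (a). For $y=0$ it shows that $\varphi_t\ge t\chi(0)$ on a dense set,
hence everywhere. So $\varphi_t$ is bounded, and tends to $0$ uniformly as
$t\to0$.

(b) This is Lemma \ref{lower} for the function $t\chi$.

(c) Near a general point of $F$ choose coordinates $\zeta_1,\dots,\zeta_N$ with
$F=\{\zeta_1=0\}$. On a polydisc the measure $\mu$ is comparable to
$|\zeta_1|^{2A-2}$ times Lebesgue measure. The Schwarz lemma gives
$\ell_s\le y_s\log|\zeta_1|^2+C$ there, with $C$ independent of
$s\in\mathcal S$. Since $\chi(y)\le(y-S)/\sigma$, we get
$\varphi_t\le C-tS/\sigma$ wherever $|\zeta_1|^2<e^{-t/\sigma}$. Integrating
over this set shows that
\[ -\log\int e^{-\varphi_t}d\mu-t(A-S)/\sigma \]
is bounded above for $t>0$. This function is convex by (B) and tends to $0$ as
$t\to0$. So it is nonpositive. \qed

\bigskip
\noindent\textsc{Proof of Theorem \ref{crit}:} Let $\tau>0$ be small and put
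\[ \eps=\tau^3,\qquad T=\tau^{-1/4},\qquad a=\tau T=\tau^{3/4}. \]
The symbols $o(\cdot)$ refer to $\tau\to0$ and depend only on $\lambda$. Note
that $a^3+\eps=o(\tau^2)$.

Suppose that $A-S<\eps\sigma$. Take $\varphi_\tau$ from Lemma \ref{ray} and put
\[ \varphi=\max(\varphi_\tau,-a),\qquad \bar\varphi=\int\varphi\,d\nu . \]
Then $\varphi$ is $\omega$-psh and $|\varphi|\le a$. By the Cauchy--Schwarz
inequality, (\ref{ricci}), Lemma \ref{ray}(a) and (\ref{tails}),
\[ \int_{\varphi_\tau<-a}e^{-\varphi_\tau}d\mu
 \le2\bigl(\Ex\,[e^{-2\tau Z}1_{Z<-T}]\bigr)^{1/2}=o(\tau^2). \]
So Lemma \ref{ray}(c) gives $\int e^{-\varphi}d\mu\ge1-o(\tau^2)$. By
(\ref{ricci}) the same holds with $\nu$ in place of $\mu$. Since
$\log\int e^{-\varphi}d\nu=-\bar\varphi+\frac12\Var(\varphi)+O(a^3)$, we obtain
\begin{equation}\label{up}
 \bar\varphi\le\tfrac12\Var(\varphi)+o(\tau^2).
\end{equation}
On the other hand $\En(\varphi)\ge\En(\varphi_\tau)\ge-o(\tau^2)$, by Lemma
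\ref{ray}(b) and (\ref{tails}). Proposition \ref{energy} therefore gives
\begin{equation}\label{down}
 \bar\varphi\ge\kappa\Var(\varphi)-o(\tau^2).
\end{equation}
As $\kappa>\frac12$, the inequalities (\ref{up}) and (\ref{down}) force
$\Var(\varphi)=o(\tau^2)$ and $\bar\varphi=o(\tau^2)$. Hence
$\int\varphi_+d\nu=o(\tau)$. But Lemma \ref{ray}(a) and (\ref{tails}) show that
\[ \int\varphi_+\,d\nu\ge\tau\,\Ex\min(Z_+,T)\ge c_1\tau-o(\tau). \]
This is a contradiction once $\tau$ is small in terms of $\lambda$. \qed

\section{The quotient of an irreducible representation}

Let $G\subset SL(V)$ be nontrivial, connected, semisimple and irreducible. Put
\[ D=\dim V,\qquad\gamma=\dim G,\qquad P=\mathbb P(V),\qquad X=P\git G . \]
Throughout this section $\eta>0$ is smaller than a suitable absolute constant,
and we assume that
\begin{equation}\label{large}
 D\ge\eta^{-3}\gamma^6 .
\end{equation}
All constants $C$ and all implied constants are absolute.

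Fix a maximal compact subgroup $K\subset G$ and a $K$-invariant Hermitian
product on $V$. Let $\mathfrak p$ be the space of Hermitian operators in the
Lie algebra $\mathfrak g$, so that $G=K\exp\mathfrak p$. For
$\xi\in\mathfrak g$ put $|\xi|^2=\tr(\xi^*\xi)/D$. The operator norm is denoted
by $\|\cdot\|$. Identify $\mathfrak p$ with $\mathbb R^\gamma$ by an
orthonormal basis $\xi_1,\dots,\xi_\gamma$. By Schur's lemma the Casimir
operator is a scalar, and taking the trace determines it. Using also the
Cauchy--Schwarz inequality, we have
\begin{equation}\label{cas}
 \sum_a\xi_a^2=\gamma\cdot\mathrm{id},\qquad
 \|\xi\|\le\sqrt\gamma\,|\xi|\quad\text{for all }\xi\in\mathfrak g .
\end{equation}
Define the moment map $q:P\to\mathbb R^\gamma$ and a positive semidefinite
Hermitian matrix $B$ by
\[ q_a(x)=\frac{\langle\xi_ax,x\rangle}{|x|^2},\qquad
   B_{ab}(x)=\frac{\langle\xi_ax,\xi_bx\rangle}{|x|^2}. \]
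By (\ref{cas}) we have $\tr B=\gamma$, hence $\det B\le1$. The imaginary part
of $B$ is a linear function of $q$, so $B$ is real on $M=q^{-1}(0)$.

Let $P^\circ\subset P$ be the open set of stable points whose stabilizer
consists of scalars. The quotient map $\pi:P^\circ\to U:=\pi(P^\circ)$ is a
principal bundle under the image of $G$ in $PGL(V)$, and $U$ is a smooth open
subset of $X$.

\begin{lema}\label{codim}
The complements of $P^\circ$ in $P$ and of $U$ in $X$ have codimension at least
two. The divisor $-K_X$ is $\mathbb Q$-Cartier and ample, and $H^0(X,-kK_X)$ is
the space of invariants of degree $kD$.
\end{lema}

\pf Let $\xi\in\mathfrak p$ have $|\xi|=1$ and eigenvalues $t_j$. Then
$\sum t_j=0$, $\sum t_j^2=D$ and $|t_j|\le\sqrt\gamma$. So
$\sum|t_j|\ge D/\sqrt\gamma$, and at least $D/2\gamma$ of the $t_j$ are
negative. By the Hilbert--Mumford criterion, the nonstable locus is therefore
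the union of the $G$-translates of finitely many linear subspaces of
codimension at least $D/2\gamma$.

By (\ref{cas}) every nonzero element of $\mathfrak g$ has rank at least
$D/\gamma$. Suppose that $g\in G$ is not a scalar and has an eigenspace of
codimension $c$. By Schur's lemma $g\xi g^{-1}-\xi\ne0$ for some
$\xi\in\mathfrak g$, and this element has rank at most $2c$. So
$c\ge D/2\gamma$. Altogether $P\setminus P^\circ$ has codimension at least
$D/2\gamma-\gamma\ge2$.

As $G$ is connected and has no nontrivial characters, the ring of invariants is
factorial. A prime divisor of $X$ is thus defined by a single invariant. Its
zero set in $P$ meets $P^\circ$, so the divisor meets $U$. Finally
$\pi^*K_U=K_{P^\circ}=\mathcal O(-D)$ equivariantly, which gives the remaining
assertions. \qed

\bigskip
We give $P$ the form $\omega_P=D\,dd^c\log|x|^2$ and the unitarily invariant
probability measure $\nu_P$. Recall the following facts on K\"ahler quotients
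(see \cite[Chapter 8]{MFK} and \cite{Ki}). The natural map $M/K\to X$ is a
homeomorphism. For $u\in X$ let $x_u$ be a unit vector representing a point of
$M$ over $u$. The rule $|s|(u)=|s(x_u)|$ defines a continuous metric on $-K_X$.
Its curvature $\omega$ on $U$ is the reduced K\"ahler form. That is, at
$x\in M\cap P^\circ$ the map $d\pi$ is an isometry from
$(\mathbb Cx+\mathfrak gx)^\perp$, with the metric $\omega_P$, onto
$T_{\pi(x)}U$. By continuity the local weights are psh on all of $X$.

Let $\nu$ and $\mu$ be the measures of this metric. The next lemma shows in
particular that $\mu$ can be normalized. In the coordinates $g=ke^\xi$, Haar
measure on $G$ is $j(\xi)\,dk\,d\xi$, where
$j(\xi)=\det(\sinh(\operatorname{ad}\xi)/\operatorname{ad}\xi)|_{\mathfrak p}$.
The eigenvalues of $\operatorname{ad}\xi$ are at most $2\|\xi\|$ in absolute
value, so
\begin{equation}\label{jac}
 1\le j(\xi)\le e^{\gamma^2|\xi|^2}.
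\end{equation}

\begin{lema}\label{measures}
The variety $X$ is a Fano variety. There is a constant multiple $\mu'$ of $\mu$
such that, for all $K$-invariant measurable functions $f\ge0$ on $P$,
\begin{equation}\label{fub}
 \int_Pf\,d\nu_P=\int_U\int_{\mathfrak p}
 f(e^\xi x_u)\,|e^\xi x_u|^{-2D}j(\xi)\,d\xi\,d\mu'(u).
\end{equation}
The measure $\nu'=\det B(x_u)^{-1}\mu'$ is a constant multiple of $\nu$.
\end{lema}

\pf Let $\Theta$ be the contraction of the holomorphic volume form of $V$ with
the Euler field. Then $\nu_P$ is proportional to $|x|^{-2D}|\Theta|^2$. Let
$x(u)\in V$ lift a local holomorphic section of $\pi$. Since $\Theta$ is
$G$-invariant, its pullback under $(g,u)\mapsto gx(u)$ is $dg\wedge\Theta_U$.
Here $dg$ is an invariant holomorphic volume form on $G$, and $\Theta_U$ is the
pullback of $\Theta(\xi_1x,\dots,\xi_\gamma x,\,\cdot\,)$ by $x(u)$. The measure
$\mu$ is proportional to $(\min_g|gx(u)|)^{-2D}|\Theta_U|^2$, and the minimum
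is attained over $M$. This gives (\ref{fub}).

For a unit vector $x$ over $M$, the vectors $\xi_ax$ are orthogonal to $x$ and
have Gram matrix $B(x)$. So the form
$\Theta(\xi_1x,\dots,\xi_\gamma x,\,\cdot\,)$ on
$(\mathbb Cx+\mathfrak gx)^\perp$ has squared norm $\det B(x)$. Hence $\mu$ is
proportional to $\det B(x_u)\,\nu$. As $\det B\le1$, it has finite mass. This
means that $X$ is klt \cite[Section 3]{BBEGZ}. \qed

\bigskip
We now single out the region where the quotient map is almost a product. Put
$r=\eta\gamma^{-5/2}$ and
\[ M'=\{x\in M:\|B(x)-1\|\le\eta/\gamma\},\qquad
 \mathcal T=\{e^\xi x:x\in M',\ \xi\in\mathfrak p,\ |\xi|\le r\}. \]
Both sets are compact and $K$-invariant. Let $U'=\pi(M'\cap P^\circ)$.

For a unit vector $y$ and $\xi\in\mathfrak p$, the function
$L(t)=\log|e^{t\xi}y|^2$ satisfies
\begin{equation}\label{der}
 L'=2\,q\cdot\xi,\qquad L''=4\bigl(\xi^{T}B\xi-(q\cdot\xi)^2\bigr),
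\end{equation}
where $q$ and $B$ are evaluated at $e^{t\xi}y$. If $|\xi|\le r$, then by
(\ref{cas}) the unit vector along $e^\xi y$ differs from $y$ by
$O(\sqrt\gamma\,|\xi|)$. Applying (\ref{cas}) again, we get
\begin{equation}\label{lip}
 |q(e^\xi y)-q(y)|\le C\gamma|\xi|,\qquad
 \|B(e^\xi y)-B(y)\|\le C\gamma^{3/2}|\xi| .
\end{equation}

Recall also that the eigenvalues of $-\Delta$ on $(P,\omega_P)$ are
$p(p+D-1)/D$ for $p=0,1,2,\dots$. The eigenfunctions with eigenvalue $1$ are
the functions $\langle Hx,x\rangle/|x|^2$ with $\tr H=0$. Such a function has
squared $L^2$-norm $\tr(H^*H)/(D(D+1))$. All higher eigenvalues exceed $2$.

\begin{lema}\label{cutoff}
There is a $K$-invariant Lipschitz function $\vartheta:P\to[0,1]$, with compact
support contained in $\mathcal T\cap P^\circ$, such that
\[ \nu_P(\vartheta\ne1)=O(\eta),\qquad
   \int|\partial\vartheta|^2d\nu_P=O(\eta). \]
\end{lema}

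\pf Let $c>0$ be a small absolute constant and define $\Psi\ge0$ on $P$ by
\[ c^2\Psi^2=r^{-2}|q|^2+\eta^{-2}\gamma^2\sum_{a,b}|B_{ab}-\delta_{ab}|^2 . \]
This function is $K$-invariant. We claim that $\Psi(y)\le1$ implies
$y\in\mathcal T$. Take $|y|=1$. For $|\xi|\le4cr$ and $c$ small, (\ref{lip})
gives $\|B(e^\xi y)-1\|\le\eta/\gamma$ and $|q(e^\xi y)|\le\eta$. By
(\ref{der}) it follows that
\[ \log|e^\xi y|^2\ge-2cr|\xi|+|\xi|^2 . \]
The right side is positive for $|\xi|=4cr$. So $|e^\xi y|$ has a local minimum
at some $\xi$ with $|\xi|<4cr$. Since $G=K\exp\mathfrak p$, the point $e^\xi y$
is critical for the norm on its orbit. Thus it lies in $M$, hence in $M'$. This
proves the claim.

The functions $q_a$ and $B_{ab}-\delta_{ab}$ are eigenfunctions with eigenvalue
$1$. We have $\sum_a\tr\xi_a^2=\gamma D$ and
$\sum_{a,b}\tr(\xi_a\xi_b^2\xi_a)=\gamma^2D$. As $\Psi$ is the Euclidean norm
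of a vector of such eigenfunctions,
\[ \int|\partial\Psi|^2d\nu_P\le\int\Psi^2d\nu_P
 \le\frac{\gamma^6+\gamma^4}{c^2\eta^2D}=O(\eta). \]
So $\min(1,(2-2\Psi)_+)$ satisfies both estimates and is supported in
$\mathcal T$. Multiply it by a cutoff function of the distance to
$P\setminus P^\circ$. This set has real codimension at least four, so the
additional errors can be made arbitrarily small. \qed

\begin{lema}\label{compare}
One has $\nu(U\setminus U')=O(\eta)$. The measure
$\pi_*(\nu_P|_{\mathcal T\cap P^\circ})$ is carried by $U'$, and its density
with respect to $\nu$ is $1+O(\eta)$ at every point of $U'$.
\end{lema}

\pf Put $I_0=\int_{\mathfrak p}e^{-2D|\xi|^2}d\xi$. It is at most
$(C/D)^{\gamma/2}$.

{\it I. The set $U'$.} For $u\in U'$ and $|\xi|\le r$, formulas (\ref{der}) and
(\ref{lip}) give
\[ \log|e^\xi x_u|^2=2|\xi|^2\bigl(1+O(\eta/\gamma)\bigr), \]
and $j(\xi)=1+O(\eta)$ by (\ref{jac}). A factor $1+O(\eta/\gamma)$ in the
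exponent changes a Gaussian integral on $\mathbb R^\gamma$ by a factor
$1+O(\eta)$. By Chebyshev's inequality, the region $|\xi|>r$ contributes a
fraction $O(\gamma/(Dr^2))=O(\eta)$ of these Gaussian integrals. Hence
\[ \int_{|\xi|\le r}|e^\xi x_u|^{-2D}j(\xi)\,d\xi=(1+O(\eta))\,I_0 . \]
Moreover $\det B(x_u)=1+O(\eta)$ on $U'$. In the coordinates of (\ref{fub}) the
set $\mathcal T\cap P^\circ$ is given by $u\in U'$, $|\xi|\le r$. We conclude
that
\begin{equation}\label{push}
 \pi_*(\nu_P|_{\mathcal T\cap P^\circ})=(1+O(\eta))\,I_0\,\nu'|_{U'} .
\end{equation}
Lemma \ref{cutoff} now shows that $I_0\,\nu'(U')=1+O(\eta)$.

{\it II. The complement of $U'$.} Let $W\subset P$ be the open set where
$\|B-1\|>\eta/\gamma$, and let $b_\delta$ be the volume of the ball of radius
$\delta$ in $\mathbb R^\gamma$. We have
$q(e^\xi x_u)=2B(x_u)\xi+o(|\xi|)$ as $\xi\to0$. So (\ref{fub}) and Fatou's
lemma give
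\begin{equation}\label{fatou}
 \nu'(U\setminus U')\le2^\gamma\liminf_{\delta\to0}\
 b_\delta^{-1}\,\nu_P\bigl(W\cap\{|q|<\delta\}\bigr).
\end{equation}

Let $x\in V$ be a standard complex Gaussian vector and put $Q(x)=|x|^2q(x)$.
The line through $x$ has distribution $\nu_P$. It is independent of the event
$D/2\le|x|^2\le2D$, which has probability at least $\frac12$. Suppose that this
event occurs and that the line lies in $W\cap\{|q|<\delta\}$, with $\delta$
small. Then some entry of $\operatorname{Re}B-1$ exceeds $\eta/2\gamma^2$ in
absolute value. Therefore
\begin{equation}\label{event}
 \langle Hx,x\rangle\ge\frac{\eta D}{4\gamma^2}
 \qquad\text{and}\qquad|Q(x)|<2D\delta
\end{equation}
for one of the at most $2\gamma^2$ operators
$H=\pm\bigl(\frac12(\xi_a\xi_b+\xi_b\xi_a)-\delta_{ab}\bigr)$.

Fix such an $H$. It is Hermitian and traceless, with $\|H\|\le2\gamma$ and
$\tr H^2\le\gamma D$. Put $\theta=\eta/8\gamma^3$, so that
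$\|\theta H\|\le\frac12$. Multiplying the standard Gaussian measure by
$e^{\theta\langle Hx,x\rangle}$ gives $\det\Sigma$ times the Gaussian measure
$\Prob_\Sigma$ with covariance $\Sigma=(1-\theta H)^{-1}\ge\frac23$. Since
$-\log(1-t)\le t+t^2$ for $|t|\le\frac12$, we have
$\det\Sigma\le e^{\theta^2\gamma D}$. So the probability of (\ref{event}) is at
most
\begin{equation}\label{tilt}
 \exp\Bigl(\theta^2\gamma D-\frac{\theta\eta D}{4\gamma^2}\Bigr)
 \Prob_\Sigma(|Q|<2D\delta)
 \ \le\ e^{-\gamma/(64\eta)}\,\Prob_\Sigma(|Q|<2D\delta),
\end{equation}
where we used (\ref{large}).

The characteristic function of $Q$ under $\Prob_\Sigma$ is
$\det(1-i\Sigma^{1/2}\xi\Sigma^{1/2})^{-1}$, for $\xi\in\mathfrak p$. The
singular values of $\Sigma^{1/2}\xi\Sigma^{1/2}$ are at least $\frac23$ times
those of $\xi$. The eigenvalues $t_j$ of $\xi$ satisfy
$t_j^2\le\gamma|\xi|^2$ and $\sum t_j^2=D|\xi|^2$. By concavity of the
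logarithm, the characteristic function is therefore bounded in absolute value by
\[ \prod_j\bigl(1+\tfrac49t_j^2\bigr)^{-1/2}
 \le\bigl(1+\tfrac49\gamma|\xi|^2\bigr)^{-p},\qquad p=\frac D{2\gamma}. \]
The integral of the right side over $\mathbb R^\gamma$ is at most
$(C/\gamma)^{\gamma/2}\,\Gamma(p-\gamma/2)/\Gamma(p)$, and $p\ge2\gamma$. By
Fourier inversion $Q$ has a density bounded by $(C/D)^{\gamma/2}$. Hence
$\Prob_\Sigma(|Q|<2D\delta)\le(CD)^{\gamma/2}b_\delta$. Inserting this into
(\ref{tilt}) and (\ref{fatou}), we find
\[ I_0\,\nu'(U\setminus U')\le C^\gamma e^{-\gamma/(64\eta)}=O(\eta). \]

Parts I and II show that $I_0\nu'$ has total mass $1+O(\eta)$. So
$\nu=(1+O(\eta))I_0\nu'$, and both assertions follow. \qed

\begin{prop}\label{hyp}
The quotient metric on $X$ satisfies $(P_{3/2,\,C\eta})$ and
\[ \Bigl\|\frac{d\mu}{d\nu}-1\Bigr\|_{L^2(\nu)}\le C\sqrt\eta . \]
\end{prop}

\pf By Lemma \ref{measures} we have $d\mu/d\nu=\det B/\int\det B\,d\nu$. The
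function $\det B$ takes values in $[0,1]$ and equals $1+O(\eta)$ on $U'$. Since
$\nu(U\setminus U')=O(\eta)$, the second assertion follows.

For the first, take $\vartheta$ from Lemma \ref{cutoff} and let
$\Omega\subset U'$ be the image of its support. Let $f$ be smooth on $U$ with
$|f|\le1$. Then $\hat f=\vartheta\cdot(f\circ\pi)$ is a $K$-invariant Lipschitz
function on $P$. By Schur's lemma no nonzero traceless operator commutes with
$K$. So $\hat f$ is orthogonal to the eigenfunctions with eigenvalue $1$, and
\[ 2\Var_{\nu_P}(\hat f)\le\int|\partial\hat f|^2d\nu_P
 \le\frac54\int\vartheta^2|\partial(f\circ\pi)|^2d\nu_P
 +5\int|\partial\vartheta|^2d\nu_P . \]
By Lemmas \ref{cutoff} and \ref{compare}, the left side is
$2\Var(f)+O(\eta)$ and the last term is $O(\eta)$.

The automorphism $e^{-\xi}$ of $P$ has Lipschitz constant at most
$e^{2\|\xi\|}$, and $\pi\circ e^{-\xi}=\pi$. At points of $M\cap P^\circ$ the
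differential $d\pi$ has norm one. Hence
$|\partial(f\circ\pi)|\le(1+O(\eta))\,|\partial f|\circ\pi$ on
$\mathcal T\cap P^\circ$. Using Lemma \ref{compare} once more, we obtain
\[ 2\Var(f)\le\Bigl(\frac54+O(\eta)\Bigr)\int_\Omega|\partial f|^2d\nu+O(\eta). \]
For small $\eta$ this implies $(P_{3/2,\,C\eta})$. \qed

\section{Binary forms, hypersurfaces and hyperelliptic curves}

\noindent\textsc{Proof of Theorem \ref{main}:} Let $\eps$ be the constant of
Theorem \ref{crit} for $\lambda=3/2$. Fix $\eta$ so small that Section 4
applies and that $C\sqrt\eta\le\eps$, with $C$ as in Proposition \ref{hyp}. Put
$C_0=\eta^{-3}$. This is an absolute constant. If
$\dim V\ge C_0(\dim G)^6$, then $\mathbb P(V)\git G$ is a Fano variety by Lemma
\ref{measures}. It is K-stable by Proposition \ref{hyp} and Theorem \ref{crit}.

A K-stable Fano variety has a finite automorphism group \cite{BX} and admits a
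K\"ahler--Einstein metric \cite{LTW,LXZ}. This metric has bounded local
potentials and is smooth on the smooth locus. It is unique in the class
$c_1(X)$ up to the identity component of the automorphism group \cite{BBEGZ},
and that component is trivial here. \qed

\begin{cor}\label{hyper}
For all but finitely many pairs $(n,d)$ with $n\ge1$ and $d\ge13$, the GIT
moduli space of hypersurfaces of degree $d$ in $\mathbb P^n$ is a K-stable Fano
variety with a unique K\"ahler--Einstein metric.
\end{cor}

\pf Let $V$ be the space of forms of degree $d$ in $n+1$ variables, and let $G$
be the image of $SL_{n+1}$. The hypothesis of Theorem \ref{main} reads
\[ \binom{n+d}{d}\ge C_0\,(n^2+2n)^6 . \]
For $d\ge13$ the left side is at least $n^{13}/13!$. So there is an $n_0$ such
that the inequality holds for all $n\ge n_0$ and $d\ge13$. For each $n<n_0$ it
holds for all large $d$. \qed

\bigskip
The case $n=1$ is Theorem \ref{binary}. More precisely, the conclusion holds as
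soon as $m+1\ge3^6C_0$. We finally translate this into the language of curves.

\begin{cor}
For all sufficiently large $g$ the space $\overline{\mathcal H}_g$ carries a
canonical closed positive current with bounded local potentials in the class
$f_g^*c_1(\B_{2g+2})$. It is a K\"ahler--Einstein metric of positive Ricci
curvature on the locus of smooth curves whose only nontrivial automorphism is
the hyperelliptic involution.
\end{cor}

\pf Pull back the metric of Theorem \ref{binary} by $f_g$. By
\cite[Theorem 1.1]{AL} this map is a morphism extending the isomorphism between
$\mathcal H_g$ and the space of forms with nonzero discriminant. The curves in
question correspond to forms with trivial stabilizer in $PGL_2$, and these give
smooth points of $\B_{2g+2}$. \qed

\begin{thebibliography}{99}

\bibitem{Au1} T. Aubin, \'Equations du type Monge--Amp\`ere sur les
vari\'et\'es k\"ahl\'eriennes compactes, Bull. Sci. Math. 102 (1978).

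\bibitem{Au2} T. Aubin, Meilleures constantes dans le th\'eor\`eme d'inclusion
de Sobolev et un th\'eor\`eme de Fredholm non lin\'eaire pour la transformation
conforme de la courbure scalaire, J. Funct. Anal. 32 (1979).

\bibitem{AL} D. Avritzer, H. Lange, The moduli spaces of hyperelliptic curves
and binary forms, Math. Z. 242 (2002).

\bibitem{Be1} R. Berman, K-polystability of $\mathbb Q$-Fano varieties
admitting K\"ahler--Einstein metrics, Invent. Math. 203 (2016).

\bibitem{Be2} R. Berman, From Monge--Amp\`ere equations to envelopes and
geodesic rays in the zero temperature limit, Math. Z. 291 (2019).

\bibitem{BB} R. Berman, S. Boucksom, Growth of balls of holomorphic sections
and energy at equilibrium, Invent. Math. 181 (2010).

\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi,
K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties,
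J. Reine Angew. Math. 751 (2019).

\bibitem{Bn} B. Berndtsson, A Brunn--Minkowski type inequality for Fano
manifolds and some uniqueness theorems in K\"ahler geometry, Invent. Math. 200
(2015).

\bibitem{BX} H. Blum, C. Xu, Uniqueness of K-polystable degenerations of Fano
varieties, Ann. of Math. 190 (2019).

\bibitem{Bo} C. Borell, Convex measures on locally convex spaces, Ark. Mat. 12
(1974).

\bibitem{De} J.-P. Demailly, {\it Complex Analytic and Differential Geometry},
online book.

\bibitem{Fu} K. Fujita, A valuative criterion for uniform K-stability of
$\mathbb Q$-Fano varieties, J. Reine Angew. Math. 751 (2019).

\bibitem{Ke} G. Kempf, Instability in invariant theory, Ann. of Math. 108
(1978).

\bibitem{Ki} F. Kirwan, {\it Cohomology of Quotients in Symplectic and
Algebraic Geometry}, Princeton University Press, 1984.

\bibitem{LM} R. Lazarsfeld, M. Musta\c{t}\u{a}, Convex bodies associated to
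linear series, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{Li} C. Li, K-semistability is equivariant volume minimization, Duke
Math. J. 166 (2017).

\bibitem{LTW} C. Li, G. Tian, F. Wang, The uniform version of
Yau--Tian--Donaldson conjecture for singular Fano varieties, Peking Math. J. 5
(2022).

\bibitem{LXZ} Y. Liu, C. Xu, Z. Zhuang, Finite generation for valuations
computing stability thresholds and applications to K-stability, Ann. of Math.
196 (2022).

\bibitem{MFK} D. Mumford, J. Fogarty, F. Kirwan, {\it Geometric Invariant
Theory}, third edition, Springer, 1994.

\bibitem{RWN} J. Ross, D. Witt Nystr\"om, Analytic test configurations and
geodesic rays, J. Symplectic Geom. 12 (2014).

\bibitem{SS} C. Spotti, S. Sun, Explicit Gromov--Hausdorff compactifications of
moduli spaces of K\"ahler--Einstein Fano manifolds, arXiv:1705.00377.

\bibitem{XZ} C. Xu, Z. Zhuang, Open problems in K-stability of Fano varieties,
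arXiv:2601.15576.

\bibitem{Ya} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold
and the complex Monge--Amp\`ere equation I, Comm. Pure Appl. Math. 31 (1978).

\bibitem{R2} K-stability of moduli spaces of rank-two bundles over curves,
preprint, arXiv:2612.49442.

\end{thebibliography}
\end{document}
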